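\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\TT}{\mathbb T}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\ve}{\varepsilon}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Complete localization for prevalent potentials]{Complete Anderson localization for prevalent H\"older and smooth potentials generated by shifts and skew-shifts}
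\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator
\[
[H\psi](n)=-\psi(n+1)-\psi(n-1)+\lambda V(T_\omega^n x)\psi(n),\qquad n\in\IZ,
\]
over a shift or skew-shift of the torus. For $0<\alpha<1$ and almost every $V\in C^\alpha(\TT^2)$, in the sense of prevalence, we prove positivity of the Lyapunov exponent and Anderson localization at all energies and every coupling $\lambda\ne0$, for a.e.\ frequency and phase. For prevalent potentials of any smoothness up to $C^\infty$, localization holds at all energies where the exponent is positive. For an arbitrary H\"older potential and an arbitrary phase, the exceptional energies have Hausdorff dimension zero.
\end{abstract}

\maketitle

\section{Statement of the main results}

Let $V$ be a real H\"older continuous function on $\TT^d$. Our subject is the equation
\begin{equation}\label{eq:H}
[H(x)\psi](n):=-\psi(n+1)-\psi(n-1)+\lambda V(T_\omega^nx)\psi(n)=E\psi(n),\qquad n\in\IZ .
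\end{equation}
The map $T=T_\omega$ is the shift $x\mapsto x+\omega$, with $\omega\in\Omega:=\TT^d$, or, when $d=2$, the skew-shift $(x_1,x_2)\mapsto(x_1+x_2,x_2+\omega)$, with $\omega\in\Omega:=\TT$. The monodromy matrices are
\[
M_N(x,E)=A\bigl(\lambda V(T^Nx)-E\bigr)\cdots A\bigl(\lambda V(Tx)-E\bigr),\qquad
A(v)=\begin{bmatrix}v&-1\\1&0\end{bmatrix},
\]
and the Lyapunov exponent is
\[
L(E)=L(\omega,\lambda,E)=\lim_{N\to\infty}\frac1N\int_{\TT^d}\log\|M_N(x,E)\|\,dx .
\]
We say that $H(x)$ is \emph{localized at $E$} if $L(E)>0$ and every polynomially bounded solution $\psi\not\equiv0$ of \eqref{eq:H} satisfies
\begin{equation}\label{eq:rate}
\lim_{|n|\to\infty}|n|^{-1}\log\bigl(|\psi(n)|+|\psi(n+1)|\bigr)=-L(E).
\end{equation}
By Schnol's theorem \cite{DF}, the spectral measures are carried by the energies that admit a nonzero polynomially bounded solution. Hence localization at every point of a Borel set implies that the spectrum in that set is pure point.

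Tori carry the supremum distance $\|x-y\|$. A frequency $\omega$ is \emph{Diophantine} if $\|\nu\cdot\omega\|\ge c|\nu|^{-\tau}$ for some $c,\tau>0$ and all $\nu\in\IZ^{\dim\Omega}\setminus\{0\}$. It is of \emph{Roth type} if, in addition, $\inf_{j\ge1}j^{\tau'}\|j\omega\|>0$ for every $\tau'>1/\dim\Omega$. Almost every $\omega$ is of Roth type.

For potentials we use the notion of ``almost every'' due to Hunt, Sauer and Yorke \cite{HSY}. A Borel set $\cG\subset C^s(\TT^d)$ is \emph{prevalent} if some compactly supported probability measure on $C^s(\TT^d)$ gives full mass to every translate of $\cG$. Prevalent sets are dense. Our measure is the law of the explicit random function $W$ in \eqref{eq:W}. Thus the first two theorems hold almost surely for $V=V_0+W$, whatever $V_0\in C^s$ may be.

\begin{theorem}\label{th:1}
Let $0<s<d/2$; on $\TT^2$ this allows every H\"older exponent below one. For prevalent $V\in C^s(\TT^d)$, every $\omega$ of Roth type and every $\lambda\neq0$,
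\[
\inf_{E\in\IR}L(\omega,\lambda,E)>0,
\]
and for a.e.\ $x$ the operator $H(x)$ is localized at every $E\in\IR$. Moreover, if $\vartheta>2d/(d-2s)$, then $\inf_E L(\omega,\lambda,E)\ge c|\lambda|^\vartheta$ for $|\lambda|\le1$, with $c=c(V,\omega,\vartheta)>0$.
\end{theorem}

The second theorem covers all degrees of smoothness.

\begin{theorem}\label{th:2}
Let $0<s\le\infty$. A prevalent $V\in C^s(\TT^d)$ has the following properties.
\begin{itemize}
\item[(a)] $L$ is continuous on $\Omega\times(\IR\setminus\{0\})\times\IR$, and on this whole set
\[
L(\omega,\lambda,E)\ge\log|\lambda|-C(V).
\]
\item[(b)] Let $\omega$ be Diophantine and $\lambda\ne0$. For a.e.\ $x$, the operator $H(x)$ is localized at every $E$ with $L(E)>0$. Furthermore, if $S\subset\IR$ is compact and $L_0=\min_SL>0$, then for $|n|\ge n_0(x,S)$
\begin{equation}\label{eq:dyn}
\sup_{t\in\IR}\bigl|\langle e_n,e^{-itH(x)}\mathbf 1_S(H(x))e_0\rangle\bigr|\le4e^{-L_0|n|/4}.
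\end{equation}
Here $(e_n)$ is the standard basis of $\ell^2(\IZ)$.
\end{itemize}
\end{theorem}

The third theorem excludes no potential and no phase.

\begin{theorem}\label{th:3}
Let $V\in C^\alpha(\TT^d)$ for some $\alpha>0$, let $\lambda\in\IR$, and let $\omega$ be Diophantine. For every $x\in\TT^d$ there is a set $\cE=\cE(x,\omega,\lambda)\subset\IR$ of Hausdorff dimension zero such that, for $E\notin\cE$, one has $N^{-1}\log\|M_N(x,E)\|\to L(E)$, and $H(x)$ is localized at $E$ whenever $L(E)>0$.
\end{theorem}

Our starting point is the paper of Chan, Goldstein and Schlag \cite{CGS}. Their Theorem~1.1 treats $V\in C^\alpha(\TT^2)$ under the hypothesis that $L>0$ for all $\omega$ and $E$. For a.e.\ $\omega$ and $x$ it gives decay at rate $L/2$ outside a Lebesgue null set of energies. Since the spectral measures are singular, that null set might carry all of them, so pure point spectrum does not follow. In item (4) of their introduction they ask whether the set has dimension zero, and they suggest that localization should be complete for generic smooth potentials. Theorem~\ref{th:2} proves this suggestion in the sense of prevalence. For the same potentials it removes the exceptional energies from their large coupling result, Theorem~1.2 of \cite{CGS}. In the H\"older classes of \cite{CGS}, our Theorem~\ref{th:1} also removes the hypothesis $L>0$.

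Theorem~\ref{th:3} answers the question on dimension, with a caveat about quantifiers. The statement in \cite{CGS} names the null set before the phase. The proof there fixes the phase first and constructs a set that depends on it (see Proposition~4.7 and Section~5 of that paper). It is this phase-dependent form that Theorem~\ref{th:3} sharpens.

For analytic $V$ the basic results are those of Bourgain--Goldstein \cite{BG} and Bourgain--Goldstein--Schlag \cite{BGS}; see \cite{CSZ2} for recent progress and \cite{Kl} for Gevrey classes. In finite smoothness, $C^2$ potentials shaped like the cosine are understood at large coupling \cite{WZ,CSZ1}. Localization without a largeness assumption is known for monotone potentials \cite{JK,JLS} and for the tangent over a skew-shift \cite{SW}; these are discontinuous on the torus.

The closest results concern typical potentials. Chan \cite{Ch} proved positivity and localization for typical $V\in C^3(\TT)$, at large coupling and for most frequencies. Chulaevsky \cite{Chu} and Chulaevsky--Sodin \cite{CS} proved localization for randomly chosen smooth $V$, again at strong disorder. For a Diophantine rotation of $\TT$ and one prescribed phase, Damanik and Gorodetski \cite{DG} found a dense set of $V\in C^s(\TT)$, $s<1/2$, with pure point spectrum. Their theorem does not address other orbits or the Lyapunov exponent. Finally, Goldsheid and Sodin \cite{GSo} bound the set of non-Lyapunov energies more finely than Theorem~\ref{th:3} does, but they assume a locally uniform large deviation estimate. Such an estimate forces $L$ to be continuous in $E$, which can fail even for Gevrey potentials and Diophantine frequencies \cite{XZ}.

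Our proofs involve no induction on scales. The series $W$ is a ``randelette expansion'' in the sense of Chulaevsky. The idea of combining one fine generation of it with Stollmann's lemma \cite{St} is also his \cite{Chu}. We apply it to many independent phases at once. The resulting probabilities are small enough for a union bound over $\omega$, $\lambda$ and $E$. This gives a modulus of continuity for the density of states of an individual potential, and separation of the spectra of disjoint intervals.

As in \cite{CGS}, we compare long intervals with short ones by eigenvalue interlacing. As in \cite{JK}, we then bound determinants from below through the Thouless formula. The passage from separated spectra to decay is classical \cite{DK,BG}. For Theorem~\ref{th:1} we show that the monodromy matrices grow faster than any power at one finite scale. The mechanism is that of slowly decaying random potentials \cite{KS,Si}, which also underlies \cite{DG}. H\"older continuity of the density of states turns this growth into $L>0$. Bounds on the density of states were used earlier to prove positivity in \cite{Kr,SS}.

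Some comments on the scope of the results are in order.
\begin{itemize}
\item[(1)] We do not prove complete localization for \emph{every} H\"older potential with $L>0$, nor that $\cE$ can always be chosen independently of $x$. The question in \cite{CGS}, whether a smooth potential with $L>0$ can have purely singular continuous spectrum for a.e.\ $\omega$, is not settled here. By Theorem~\ref{th:2}, any example lies outside a prevalent set.
\item[(2)] Some potentials must be excluded from the first two theorems. Constants violate the lower bounds on $L$, and the potentials of \cite{XZ} violate continuity.
\item[(3)] For shifts, Theorem~\ref{th:1} needs an upper bound on $s$, since small and sufficiently smooth potentials have absolutely continuous spectrum \cite{Cai}. We do not know whether $d/2$ is the optimal bound.
\end{itemize}

\section{Elimination of resonances by variation of the potential}\label{sec:2}

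Fix $0<s\le\infty$, put $\alpha=\min(s,1)$, and write $[\,\cdot\,]_\alpha$ for the H\"older seminorm. The iterates of the skew-shift are
\[
T_\omega^jx=\bigl(x_1+jx_2+\tfrac12j(j-1)\omega,\ x_2+j\omega\bigr).
\]
Thus both types of dynamics satisfy
\begin{equation}\label{eq:lip}
\|T_\omega^jx-T_{\omega'}^jx'\|\le(1+|j|)\|x-x'\|+j^2\|\omega-\omega'\|,
\qquad
\|T_\omega^ix-T_\omega^jx\|\ge\|(i-j)\omega\|.
\end{equation}

Choose a smooth $\chi\ge0$, supported in $(-1,1)$, with $\sum_{j\in\IZ}\chi(t-j)=1$. For $m\ge1$ and $\nu\in\{0,\dots,2^m-1\}^d$, let $\phi_{m,\nu}$ be the periodization of $\prod_i\chi(2^mx_i-\nu_i)$. For each $m$ these functions form a partition of unity on $\TT^d$. Their supports have diameter at most $2^{1-m}$, and at most $2^d$ of them are nonzero at any point. Let $\xi_{m,\nu}$ be independent and uniform on $[-1,1]$, and set
\begin{equation}\label{eq:W}
W=\sum_{m\ge1}a_m\sum_\nu\xi_{m,\nu}\phi_{m,\nu},\qquad
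a_m=\begin{cases}m^{-2}2^{-sm},&s<\infty,\\ 2^{-m^2},&s=\infty.\end{cases}
\end{equation}
For every finite $r$, the inner sum has $C^r$ norm $O(2^{rm})$. So the series converges in $C^s$, uniformly in $\xi$, and the law of $W$ is compactly supported. In particular $\|W\|_\infty$ and $[W]_\alpha$ have deterministic bounds.

We need the following special case of Stollmann's lemma.

\begin{lemma}\label{lem:wegner}
Let $Y$ be a real symmetric $\ell\times\ell$ matrix, and let $D_1,\dots,D_q$ be real diagonal matrices whose sum is the identity. If $\xi_1,\dots,\xi_q$ are independent and uniform on $[-1,1]$, then for $a,\delta>0$ and $E\in\IR$
\[
\IP\Bigl\{\dist\Bigl(E,\spec\bigl(Y+a\textstyle\sum_i\xi_iD_i\bigr)\Bigr)<\delta\Bigr\}\le\ell q\delta/a .
\]
\end{lemma}

\begin{proof}
Every point of $[-1,1]^q$ has the form $\zeta+t(1,\dots,1)$, with $\zeta$ in one of the $q$ faces $\{\zeta_i=-1\}$. This parametrization has Jacobian one. Each ordered eigenvalue is an affine function of $t$ with slope $a$. It therefore lies within $\delta$ of $E$ on a subset of the cube of volume at most $q2^{q-1}\cdot2\delta/a$. Divide by $2^q$ and sum over the eigenvalues.
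\end{proof}

For a finite interval $I\subset\IZ$, let $H_I(x)$ be the Dirichlet restriction of $H(x)$. Let $\tH_I(x)$ be the matrix with diagonal $(V(T_\omega^jx))_{j\in I}$ and with entries $-\ve$ on the two adjacent diagonals. Thus $H_I=\lambda\tH_I$ when $\ve=1/\lambda$. Put
\[
N_m=\lfloor2^{m/4}\rfloor,\qquad\delta_m=(4^{-m}a_m)^2 .
\]

\begin{defi}
For $\theta=(\omega,\ve,E)$, let $\cB_m(\theta;\delta,r)$ be the set of $x\in\TT^d$ for which at least one of the following holds:
\begin{itemize}
\item[(R1)] $\dist(E,\spec\tH_{[1,N_m]}(x))<\delta$;
\item[(R2)] there are nonempty intervals $I,J\subset[-N_m,N_m]$ such that $\|T^ix-T^jx\|>r$ for all $i\in I$, $j\in J$, and $\dist(\spec\tH_I(x),\spec\tH_J(x))<\delta$.
\end{itemize}
We abbreviate $\cB_m(\theta)=\cB_m(\theta;\delta_m,2^{2-m})$ and $\cB'_m(\theta)=\cB_m(\theta;2\delta_m,2^{1-m})$.
\end{defi}

The point of the next estimate is its uniformity. In particular, it imposes no arithmetic condition on $\omega$.

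\begin{prop}\label{prop:elim}
There is $\gamma=\gamma(s,d)\in(0,1/4)$ with the following property. Let $\cG$ be the set of $V\in C^s(\TT^d)$ such that, for all sufficiently large $m$,
\begin{equation}\label{eq:G}
\sup\bigl\{\mes\cB_m(\omega,\ve,E):\ \omega\in\Omega,\ |\ve|\le\delta_m^{-2},\ E\in\IR\bigr\}\le2^{-\gamma m}.
\end{equation}
Then $\cG$ is Borel, and $\IP\{V_0+W\in\cG\}=1$ for every $V_0\in C^s(\TT^d)$.
\end{prop}

\begin{proof}
Conditions (R1) and (R2) are open in $(V,x)$. By Fatou's lemma, the left-hand side of \eqref{eq:G} is lower semicontinuous in $V$. Hence $\cG$ is an $F_\sigma$ set.

Let $V=V_0+W$, let $m$ be large, and write $N=N_m$, $\delta=\delta_m$. We may assume $|E|\le3\delta^{-2}$, since otherwise (R1) is void, while (R2) does not involve $E$. The remaining parameter set has a $\delta^{3/\alpha}$-net $\Theta$ with $\#\Theta\le\delta^{-D}$, where $D=D(s,d)$ is a positive integer. Replace $\theta$ by a nearest point $\theta'\in\Theta$. By \eqref{eq:lip} and $N^2\le\delta^{-1}$, the energy, the points $T^jx$ with $|j|\le N$, and the matrices $\tH_I(x)$ all move by $O(\delta^2)$. Therefore
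\begin{equation}\label{eq:net}
\cB_m(\theta)\subset\cB'_m(\theta').
\end{equation}

Condition on all $\xi_{m',\nu}$ with $m'\ne m$, and fix $\theta'$ and $x$. Then $\tH_I(x)$ has the form required in Lemma~\ref{lem:wegner}, with $a=a_m$. The diagonal matrices are the nonzero ones among $\operatorname{diag}(\phi_{m,\nu}(T^jx))_{j\in I}$, and there are at most $2^d|I|$ of them. So (R1) has probability at most $CN^2\delta/a_m$. In (R2), the matrices $\tH_I$ and $\tH_J$ depend on disjoint sets of variables. We condition on those entering $\tH_J$ and apply the lemma at each of its eigenvalues. Summing over the $O(N^4)$ pairs $I,J$, we get the conditional bound
\begin{equation}\label{eq:one}
\IP\{x\in\cB_m'(\theta')\}\le CN^7\delta/a_m\le\delta^{1/2}.
\end{equation}

Let $p=2D+4$. Call $(x^1,\dots,x^p)\in(\TT^d)^p$ \emph{scattered} if
\[
\|T^ix^k-T^jx^l\|>2^{1-m}\qquad\text{for all }k\ne l\text{ and }|i|,|j|\le N.
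\]
Since $T$ preserves measure, the tuples that are not scattered have measure at most $p^2(2N+1)^22^{2-m}\le C2^{-m/2}$. For a scattered tuple, the $p$ events $\{x^k\in\cB'_m(\theta')\}$ involve disjoint sets of the variables $\xi_{m,\nu}$. They are thus conditionally independent.

Let $Z(\theta')$ be the measure of the set of scattered tuples in $\cB'_m(\theta')^p$. By \eqref{eq:one} and Fubini's theorem,
\[
\IE\sum_{\theta'\in\Theta}Z(\theta')\le\delta^{-D+p/2}=\delta^2 .
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely $\max_\Theta Z\le\delta_m$ for all large $m$. Then, for large $m$ and all $\theta'\in\Theta$,
\[
(\mes\cB'_m(\theta'))^p\le\delta_m+C2^{-m/2}\le2^{-m/3}.
\]
Together with \eqref{eq:net}, this proves the proposition with $\gamma=1/(3p)$.
\end{proof}

\begin{corollary}\label{cor:sep}
Let $V\in\cG$, let $\omega$ be Diophantine, and let $\lambda\ne0$. For a.e.\ $x$, all $n\ge n_0(x)$ and all disjoint nonempty intervals $I,J\subset[-n,n]$,
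\[
\dist\bigl(\spec H_I(x),\spec H_J(x)\bigr)\ge\exp(-\log^3n).
\]
\end{corollary}

\begin{proof}
By \eqref{eq:G}, almost every $x$ lies in only finitely many of the sets $\cB_m(\omega,1/\lambda,0)$. Take $m=\lceil C\log n\rceil$, with $C=C(\omega)$ so large that $N_m\ge n$ and $\|j\omega\|>2^{2-m}$ for $1\le j\le2n$. By \eqref{eq:lip}, the intervals $I,J$ satisfy the first requirement in (R2). So the distance in question is at least $|\lambda|\delta_m$. It remains to note that $\log(1/\delta_m)=O(m^2)$.
\end{proof}

\section{The density of states and uniform estimates for Dirichlet determinants}\label{sec:3}

Put $B=2+|\lambda|\|V\|_\infty$, so that $[-B,B]$ contains the spectra of all $H(x)$ and $H_I(x)$. Let $\mu_{N,x}$ be the normalized eigenvalue counting measure of $H_{[1,N]}(x)$, and let $\mu_N=\int\mu_{N,x}\,dx$. Comparing moments shows that $\mu_N$ converges weakly to the density of states $\mu$, defined by
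\[
\int g\,d\mu=\int_{\TT^d}\langle e_0,g(H(x))e_0\rangle\,dx .
\]
The Thouless formula \cite{CrS} states that
\begin{equation}\label{eq:thouless}
L(E)=\int\log|t-E|\,d\mu(t)\qquad\text{for every }E\in\IR .
\end{equation}
If $T$ is not ergodic, it follows by integration over the ergodic components. We write $\mu(E,t)$ for $\mu((E-t,E+t))$. By \eqref{eq:thouless} and Fubini's theorem, for $\eta>0$,
\begin{equation}\label{eq:trunc}
\int\log\max(|t-E|,\eta)\,d\mu(t)-L(E)=\int_0^\eta\mu(E,t)\,\frac{dt}t .
\end{equation}

\begin{lemma}\label{lem:dos}
Let $V$ be H\"older continuous, and let $g$ be a Lipschitz function on $[-B,B]$ with total variation $\Var g$.
\begin{itemize}
\item[(1)] For all $\omega$ and $\ell\ge1$, one has $\bigl|\int g\,d(\mu_\ell-\mu)\bigr|\le C\ell^{-1}\Var g$, with an absolute constant $C$.
\item[(2)] If $\omega$ is Diophantine, there are $C,\sigma>0$, independent of $g$, $x$ and $N$, such that $\bigl|\int g\,d(\mu_{N,x}-\mu)\bigr|\le CN^{-\sigma}\Lip g$.
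\end{itemize}
\end{lemma}

\begin{proof}
After subtracting a constant we may assume $|g|\le\Var g$. A symmetric perturbation of rank $r$ changes the eigenvalue counting function by at most $r$. Hence it changes the trace of $g$ by at most $r\Var g$.

Let $\ell\le N$ and $0\le i<\ell$. Delete from $H_{[1,N]}(x)$ the bonds $(j,j+1)$ with $j\equiv i\pmod\ell$. This perturbation has rank $O(N/\ell)$. It leaves blocks $H_{[1,\ell]}(T^jx)$ and at most two shorter ones. Averaging over $i$ gives
\begin{equation}\label{eq:blocks}
\Bigl|\int g\,d\mu_{N,x}-\frac1N\sum_{j=0}^{N-1}h(T^jx)\Bigr|\le C\Bigl(\frac1\ell+\frac\ell N\Bigr)\Var g,
\qquad h(x):=\int g\,d\mu_{\ell,x}.
\end{equation}
Integrating in $x$ and letting $N\to\infty$ proves (1).

Suppose $V\in C^\alpha$. By \eqref{eq:lip} and the min-max principle, $[h]_\alpha\le C\ell\Lip g$. By Proposition~\ref{prop:erg}, the average in \eqref{eq:blocks} differs from $\int g\,d\mu_\ell$ by at most $C\ell N^{-\sigma_0}\Lip g$. Now (2) follows from (1) with $\ell=\lceil N^{\sigma_0/2}\rceil$.
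\end{proof}

\begin{defi}
An energy $E$ is \emph{$K$-regular} if $\mu(E,t)\le K|\log t|^{-5}$ for $0<t\le1/2$. It is \emph{regular} if it is $K$-regular for some $K$.
\end{defi}

\begin{lemma}\label{lem:reg}
\leavevmode
\begin{itemize}
\item[(1)] For any $V,\omega,\lambda$, the energies that are not regular form a set of Hausdorff dimension zero.
\item[(2)] Let $V\in\cG$. There are $C=C(V)$ and $\beta=\beta(s,d)\in(0,1)$ such that, for all $\omega$, $E$, $\lambda\ne0$ and $0<t\le\min(1,|\lambda|)$,
\begin{equation}\label{eq:mod}
\mu(E,|\lambda|t)\le Cw(t),\qquad
w(t):=\begin{cases}t^\beta,&s<\infty,\\ \exp\bigl(-\beta|\log t|^{1/2}\bigr),&s=\infty.\end{cases}
\end{equation}
In particular, all energies are $K$-regular with one $K=K(V,\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Fix $b>0$. If $E$ is not regular, then $\mu(E,t)\ge|\log t|^{-5}\ge t^b$ for arbitrarily small $t$. By Vitali's covering lemma, the set of such $E$ has finite $b$-dimensional Hausdorff measure.

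(2) Let $m$ be large and $|\lambda|\ge\delta_m^2$. By (R1) and \eqref{eq:G},
\[
\mu_{N_m}(E,|\lambda|\delta_m)\le\mes\cB_m(\omega,1/\lambda,E/\lambda)\le2^{-\gamma m}.
\]
Apply Lemma~\ref{lem:dos}(1) to trapezoidal functions increasing to the indicator of this open interval. We obtain
\[
\mu(E,|\lambda|\delta_m)\le2^{-\gamma m}+C/N_m\le C2^{-\gamma m}.
\]
Given a small $t\le|\lambda|$, choose $m$ with $\delta_{m+1}<t\le\delta_m$. Then $|\lambda|\ge\delta_{m+1}\ge\delta_m^2$, so the last bound applies. Also $|\log t|=O(m)$ if $s<\infty$, and $|\log t|=O(m^2)$ if $s=\infty$. This proves \eqref{eq:mod} for $t\le t_0(V)$. Larger $t$ are covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}(a)]
Let $V\in\cG$ and $0<\eta\le\min(1,|\lambda|)$. By \eqref{eq:trunc} and \eqref{eq:mod},
\[
0\le\int\log\max(|t-E|,|\lambda|\eta)\,d\mu(t)-L(\omega,\lambda,E)\le C\int_0^\eta w(t)\,\frac{dt}t .
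\]
The right-hand side is finite and tends to zero with $\eta$. For $|\lambda|\ge1$, the choice $\eta=1$ gives the lower bound on $L$. For $|\lambda|<1$ that bound follows from $L\ge0$.

The moments of $\mu$ are continuous in $(\omega,\lambda)$, so the truncated integral is continuous in $(\omega,\lambda,E)$. On $\{\lambda\ne0\}$, the function $L$ is therefore a locally uniform limit of continuous functions.
\end{proof}

Let $f_I(x,E)=\det(H_I(x)-E)$, with $f_\emptyset=1$, and write $f_N=f_{[1,N]}$. For $N\ge2$,
\begin{equation}\label{eq:mon}
M_N=\begin{bmatrix}f_{[1,N]}&-f_{[2,N]}\\ f_{[1,N-1]}&-f_{[2,N-1]}\end{bmatrix}.
\end{equation}
Given $x$ and $E$, call an interval $I$ \emph{resonant} if
\[
\dist(E,\spec H_I(x))<\exp(-\log^4|I|).
\]
The next statement takes the place of a large deviation theorem. It holds for every phase.

\begin{prop}\label{prop:det}
Let $V$ be H\"older continuous and $\omega$ Diophantine. There are $C$ and $N_*$, depending only on $V,\omega,\lambda,K$, such that for every $K$-regular $E$, every $x$ and every $N\ge N_*$,
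\begin{equation}\label{eq:up}
\log|f_N(x,E)|\le NL(E)+CN/\log N .
\end{equation}
If $[1,N]$ is not resonant, then also
\begin{equation}\label{eq:low}
\log|f_N(x,E)|\ge NL(E)-CN/\log N .
\end{equation}
\end{prop}

\begin{proof}
Put $\eta=N^{-\sigma/2}$ and $g(t)=\log\max(|t-E|,\eta)$, so that $\Lip g\le\eta^{-1}$. By Lemma~\ref{lem:dos}(2), \eqref{eq:trunc} and regularity,
\[
\int g\,d\mu_{N,x}=L(E)+O\bigl((\log N)^{-4}\bigr).
\]
Since $N^{-1}\log|f_N(x,E)|=\int\log|t-E|\,d\mu_{N,x}(t)$, this proves \eqref{eq:up}.

Next apply Lemma~\ref{lem:dos}(2) to a trapezoidal function that equals one for $|t-E|\le\eta$ and vanishes for $|t-E|\ge2\eta$. This gives
\[
\mu_{N,x}(E,\eta)\le\mu(E,2\eta)+C\eta\le C(\log N)^{-5}.
\]
If $[1,N]$ is not resonant, it follows that
\[
\int\bigl(g(t)-\log|t-E|\bigr)\,d\mu_{N,x}(t)\le\mu_{N,x}(E,\eta)\log^4N\le C/\log N,
\]
which yields \eqref{eq:low}.
\end{proof}

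\section{Green function bounds and the proofs of Theorems \ref{th:2} and \ref{th:3}}\label{sec:4}

For $a\le i\le j\le b$ and $z\notin\spec H_{[a,b]}(x)$, Cramer's rule gives
\begin{equation}\label{eq:cramer}
G_{[a,b]}(i,j):=(H_{[a,b]}(x)-z)^{-1}(i,j)=\frac{f_{[a,i-1]}(x,z)\,f_{[j+1,b]}(x,z)}{f_{[a,b]}(x,z)} .
\end{equation}

\begin{lemma}\label{lem:green}
Let $V$ be H\"older continuous, $\omega$ Diophantine, and $E$ a $K$-regular energy. Let $\psi\not\equiv0$ solve \eqref{eq:H}.
\begin{itemize}
\item[(1)] If $[a,b]$ is not resonant and has length $N\ge N_*$, then for $n\in[a,b]$
\[
|\psi(n)|\le e^{CN/\log N}\Bigl(e^{-L(E)(n-a)}|\psi(a-1)|+e^{-L(E)(b-n)}|\psi(b+1)|\Bigr).
\]
Here $C$ depends only on $V,\omega,\lambda,K$ and an upper bound for $|E|$.
\item[(2)] $\liminf_{|n|\to\infty}|n|^{-1}\log(|\psi(n)|+|\psi(n+1)|)\ge-L(E)$.
\end{itemize}
\end{lemma}

\begin{proof}
With $z=E$ we have
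\[
\psi(n)=G_{[a,b]}(a,n)\psi(a-1)+G_{[a,b]}(n,b)\psi(b+1).
\]
Proposition~\ref{prop:det} is uniform in $x$, so it applies to translated intervals. By \eqref{eq:up}, and trivially for lengths below $N_*$, we have $\log|f_I|\le|I|L(E)+CN/\log N$ whenever $|I|\le N$. Inserting this and \eqref{eq:low} in \eqref{eq:cramer} proves (1).

By \eqref{eq:mon} and \eqref{eq:up}, the monodromy matrix of any interval of length $N$ has norm at most $e^{NL(E)+o(N)}$. Its inverse has the same norm. Since $(\psi(0),\psi(1))\ne0$, this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
Let $\cE$ be the union of two sets. The first consists of the energies that are not regular. It has dimension zero by Lemma~\ref{lem:reg}(1). The second consists of the energies for which $[1,N]$ or $[-N,-1]$ is resonant for infinitely many $N$. At a given $N$, resonance confines $E$ to $2N$ intervals of length $2\exp(-\log^4N)$. Since $\sum_NN\exp(-b\log^4N)<\infty$ for every $b>0$, the second set has dimension zero as well.

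Let $E\notin\cE$. Proposition~\ref{prop:det} and \eqref{eq:mon} show that $N^{-1}\log\|M_N(x,E)\|\to L(E)$. If $\psi$ is a polynomially bounded solution, apply Lemma~\ref{lem:green}(1) to $[1,2n]$ and $[-2n,-1]$. This gives $|\psi(\pm n)|\le e^{-nL(E)+o(n)}$. Together with Lemma~\ref{lem:green}(2), it proves \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}(b)]
Let $V\in\cG$, and let $x$ be as in Corollary~\ref{cor:sep}. All energies are $K$-regular with the same $K$. For large $n$ we have $2\exp(-\log^4\sqrt n)<\exp(-\log^3n)$. So there is $n_1$, independent of $E$, with the following property:
\begin{equation}\label{eq:double}
\begin{gathered}
\text{for $n\ge n_1$, two disjoint subintervals of $[-n,n]$}\\
\text{of length at least $\sqrt n$ cannot both be resonant.}
\end{gathered}
\end{equation}

Suppose that $L(E)>0$ and that $\psi\not\equiv0$ is a polynomially bounded solution. Then $[-N,N]$ is resonant for all large $N$. Indeed, otherwise Lemma~\ref{lem:green}(1), along a sequence $N\to\infty$, would give $\psi(0)=\psi(1)=0$.

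For large $n$ put $N=\lceil\sqrt n\,\rceil$. By \eqref{eq:double}, with $2n$ in place of $n$, neither $[N+1,2n]$ nor $[-2n,-N-1]$ is resonant. Lemma~\ref{lem:green}(1) gives $|\psi(\pm n)|\le e^{-nL(E)+o(n)}$, and part (2) completes the proof of \eqref{eq:rate}.

It follows that the range of $\mathbf 1_S(H(x))$ has an orthonormal basis of eigenfunctions $\psi_j$. The left-hand side of \eqref{eq:dyn} is at most $\sum_j|\psi_j(0)\psi_j(n)|$. Let $|n|$ be large and $N=\lfloor|n|/3\rfloor$. By \eqref{eq:double}, for each $j$ there is $k\in\{0,n\}$ such that $[k-N,k+N]$ is not resonant at the eigenvalue of $\psi_j$. For this $k$,
\[
|\psi_j(k)|\le e^{-L_0|n|/4}\bigl(|\psi_j(k-N-1)|+|\psi_j(k+N+1)|\bigr).
\]
Since $\sum_j|\psi_j(a)\psi_j(b)|\le1$ for all $a,b\in\IZ$, summation over $j$ proves \eqref{eq:dyn}.
\end{proof}

\section{Rough potentials at arbitrary disorder and the proof of Theorem \ref{th:1}}\label{sec:5}

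In this section $0<s<d/2$. We first prove a growth estimate for independent matrices which is uniform in the background potential. The use of a unitary representation goes back to Furstenberg \cite{Fu}. A quantitative version for Schr\"odinger matrices appears in \cite{SVW}.

\begin{lemma}\label{lem:rep}
Let $0<u\le1$, and fix $q$ disjoint pairs $\{j,j+1\}\subset[1,n]$. For indices $j$ belonging to these pairs let $v_j=b_j+u_j\xi_j$, where $b_j\in\IR$, $|u_j|\ge u$, and the $\xi_j$ are independent and uniform on $[-1,1]$. Let the other $v_j$ be real constants. Then, with an absolute constant $c>0$,
\[
\IE\|A(v_n)\cdots A(v_1)\|^{-2}\le e^{-cu^2q}.
\]
\end{lemma}

\begin{proof}
The formula $\pi(M)F=F\circ M^{-1}$ defines a unitary representation of $SL(2,\IR)$ on $L^2(\IR^2)$. If $D$ is the unit disc, then $MD\supset\|M\|^{-1}D$, and so
\[
\langle\pi(M)\mathbf 1_D,\mathbf 1_D\rangle\ge\|M\|^{-2}\|\mathbf 1_D\|^2 .
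\]
By independence, it suffices to prove that $\|\IE\,\pi(A(v_{j+1})A(v_j))\|\le e^{-cu^2}$ for each pair.

Put
\[
U(t)=\begin{bmatrix}1&t\\0&1\end{bmatrix},\qquad J=A(0),\qquad
U'(t)=JU(t)J^{-1}=\begin{bmatrix}1&0\\-t&1\end{bmatrix}.
\]
Since $A(v)=U(v)J$,
\[
A(v_{j+1})A(v_j)=U(b_{j+1})\,U(u_{j+1}\xi_{j+1})\,U'(u_j\xi_j)\,JU(b_j)J .
\]
The norm to be estimated is therefore $\|PP'\|$, where
\[
P=\IE\,\pi(U(u_{j+1}\xi_{j+1})),\qquad P'=\IE\,\pi(U'(u_j\xi_j)).
\]

Let $R=\pi(U(2))$ and $R'=\pi(U'(2))$. We claim that
\begin{equation}\label{eq:pingpong}
\|(R-1)F\|^2+\|(R'-1)F\|^2\ge\tfrac1{25}\|F\|^2 .
\end{equation}
Let $\|F\|=1$. Suppose that the cone $S=\{y\in\IR^2:|y_1|<|y_2|\}$ carries at least half of $|F|^2$. The cones $S$, $U(2)S$ and $U(-2)S$ are disjoint, so for one choice of sign
\[
\tfrac12\ge\|\mathbf 1_{U(\pm2)S}F\|=\|\mathbf 1_SR^{\mp1}F\|\ge2^{-1/2}-\|(R-1)F\| .
\]
Thus $\|(R-1)F\|>1/5$. Otherwise the cone $\{|y_2|<|y_1|\}$ carries at least half of $|F|^2$, and the same argument applies to $R'$. This proves \eqref{eq:pingpong}.

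Write $\pi(U(t))=e^{itX}$ with $X$ self-adjoint. Then $P=\sin(u_{j+1}X)/(u_{j+1}X)$. For $|u'|\ge u$ and real $y$,
\[
1-\Bigl(\frac{\sin u'y}{u'y}\Bigr)^2\ge4c_1u^2\min(1,y^2)\ge c_1u^2|e^{2iy}-1|^2,
\]
with an absolute constant $c_1>0$. By the spectral theorem,
\[
\|F\|^2-\|PF\|^2\ge c_1u^2\|(R-1)F\|^2 .
\]
The same holds for $P'$ and $R'$. Since $P'$ is a contraction commuting with $R'$, we also have $\|(R'-1)F\|\ge\|(R'-1)P'F\|$. Hence, by \eqref{eq:pingpong},
\begin{align*}
\|F\|^2-\|PP'F\|^2&\ge c_1u^2\bigl(\|(R'-1)P'F\|^2+\|(R-1)P'F\|^2\bigr)\\
&\ge\tfrac1{25}c_1u^2\|P'F\|^2\ge\tfrac1{25}c_1u^2\|PP'F\|^2 .
\end{align*}
So $\|PP'\|^2\le(1+c_1u^2/25)^{-1}$, as required.
\end{proof}

\begin{defi}
Given $m,n,x,\omega$, a time $j\in[1,n]$ is \emph{isolated} if $\|T^ix-T^jx\|>2^{1-m}$ for all $i\in[1,n]\setminus\{j\}$. A tuple $(n,x,\omega,\lambda,E)$ is \emph{$m$-admissible} if $n\le2^{dm}$, $|\lambda|,|E|\le2^m$, and $[1,n]$ contains $q$ disjoint pairs $\{j,j+1\}$ of isolated times, where
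\[
q\min(1,\lambda^2a_m^2)\ge m^3 .
\]
\end{defi}

Admissibility does not depend on $V$.

\begin{prop}\label{prop:growth}
Let $\cG'$ be the set of $V\in C^s(\TT^d)$ such that, for all sufficiently large $m$ and all $m$-admissible tuples,
\begin{equation}\label{eq:growth}
\max_{1\le k\le n}\|M_k(x,E)\|\ge e^{m^2}.
\end{equation}
Then $\cG'$ is Borel, and $\IP\{V_0+W\in\cG'\}=1$ for every $V_0\in C^s(\TT^d)$.
\end{prop}

\begin{proof}
Condition \eqref{eq:growth} is closed in $V$, so $\cG'$ is an $F_\sigma$ set.

Let $V=V_0+W$ and fix an admissible tuple. For each time $j$ in one of the $q$ pairs, choose $\nu(j)$ with $\phi_{m,\nu(j)}(T^jx)\ge2^{-d}$. Since $j$ is isolated, $\phi_{m,\nu(j)}$ vanishes at $T^ix$ for all other $i\in[1,n]$. Condition on all variables except the $\xi_{m,\nu(j)}$. Then $v_j=\lambda V(T^jx)-E$ satisfies the hypotheses of Lemma~\ref{lem:rep} with $u=2^{-d}\min(1,|\lambda|a_m)$. By Markov's inequality,
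\begin{equation}\label{eq:prob}
\IP\bigl\{\|M_n(x,E)\|\le2e^{m^2}\bigr\}\le4\exp(2m^2-c4^{-d}m^3).
\end{equation}

For each $n\le2^{dm}$, choose a maximal $e^{-4m^2/\alpha}$-separated subset of the admissible $(x,\omega,\lambda,E)$. Altogether these nets have at most $e^{Cm^2}$ points. By \eqref{eq:prob} and the Borel--Cantelli lemma, almost surely $\|M_n\|>2e^{m^2}$ at every net point, for all large $m$.

Suppose that \eqref{eq:growth} fails at some admissible tuple for such an $m$. Use primes for the quantities at a nearest net point with the same $n$. By \eqref{eq:lip}, $|v_j-v_j'|\le e^{-3m^2}$ for $1\le j\le n$, provided $m$ is large. With $M_0=M_0'=1$,
\[
M_k^{-1}M_k'=\bigl(1+M_k^{-1}(A(v'_k)-A(v_k))M_{k-1}\bigr)\,M_{k-1}^{-1}M'_{k-1}.
\]
Since $\|M_k^{-1}\|=\|M_k\|<e^{m^2}$, we get $\|M_n^{-1}M_n'\|\le(1+e^{-m^2})^n\le2$. Thus $\|M_n'\|\le2e^{m^2}$, a contradiction.
\end{proof}

The growth in \eqref{eq:growth} is far from exponential in $n$. It suffices because, for $V\in\cG$, finite scales exceed the Lyapunov growth by only a polynomial factor on average.

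\begin{prop}\label{prop:finite}
Let $V\in\cG$. There is $C=C(V)$ such that, for all $m\ge1$, $\omega\in\Omega$, $n\le2^{dm}$, $2^{-dm}\le|\lambda|\le2^m$ and $|E|\le2^m$,
\[
\int_{\TT^d}\log\max_{1\le k\le n}\|M_k(x,E)\|\,dx\le nL(\omega,\lambda,E)+Cm .
\]
\end{prop}

\begin{proof}
Put $\eta=2^{-(2+1/\beta)dm}$ and $z=E+i\eta$, with $\beta$ as in \eqref{eq:mod}. All Green function entries at $z$ are bounded by $\eta^{-1}$. By \eqref{eq:cramer}, deleting a segment at one end of an interval $I$ therefore multiplies $|f_I(x,z)|$ by at most $\eta^{-1}$. Also $|f_I(x,E)|\le|f_I(x,z)|$, since the zeros of $f_I$ are real. Thus $|f_I(x,E)|\le\eta^{-2}|f_n(x,z)|$ for every interval $I\subset[1,n]$, including the empty one. Each nonzero entry of $M_k$ is such a determinant up to sign, so
\begin{equation}\label{eq:maxM}
\max_{1\le k\le n}\|M_k(x,E)\|\le2\eta^{-2}|f_n(x,z)| .
\end{equation}

The function $\log|t-z|$ has variation $O(m)$ on $[-B,B]$. By Lemma~\ref{lem:dos}(1),
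\begin{equation}\label{eq:avf}
\int_{\TT^d}\log|f_n(x,z)|\,dx\le n\int\log|t-z|\,d\mu(t)+Cm .
\end{equation}

Finally, $\mu(E,t)\le C(2^{2dm}t)^\beta$ for all $t>0$. For $t\le2^{-2dm}$ this follows from \eqref{eq:mod}, and for larger $t$ it is trivial. By \eqref{eq:thouless},
\[
\int\log|t-z|\,d\mu(t)-L(E)=\int_0^\infty\frac{\eta^2\mu(E,t)}{t(t^2+\eta^2)}\,dt\le C(2^{2dm}\eta)^\beta=C2^{-dm}\le\frac Cn .
\]
Combining this with \eqref{eq:maxM} and \eqref{eq:avf} completes the proof.
\end{proof}

It remains to find enough isolated times.

\begin{lemma}\label{lem:iso}
Let $\omega$ be of Roth type, $0<\kappa<1$, and $n=2\lfloor2^{(d-\kappa)m}\rfloor$. For all large $m$ there is a set of phases of measure at least $1/2$ on which at least $n/4$ of the pairs $\{2i-1,2i\}\subset[1,n]$ consist of isolated times.
\end{lemma}

\begin{proof}
Put $r=2^{1-m}$. For the shift, choose $\tau'>1/d$ with $\tau'(d-\kappa)<1$. For large $m$ we have $\|l\omega\|\ge cn^{-\tau'}>r$ whenever $1\le l\le n$. So all times are isolated, for every $x$.

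For the skew-shift, choose $\tau'>1$ with $1/\tau'>1-\kappa$. Two distinct integers $l$ with $\|l\omega\|\le r$ differ by at least $cr^{-1/\tau'}$. Since $l=0$ is one of them, at most $Cnr^{1/\tau'}$ of them satisfy $0<|l|\le n$. If $i\ne j$ and $\|T^ix-T^jx\|\le r$, then $i-j$ is such an integer. Moreover, the first coordinate of $T^ix-T^jx$ is $(i-j)x_2$ plus a constant, so it lies within $r$ of zero on a set of measure at most $2r$.

A given time therefore fails to be isolated on a set of measure at most $Cnr^{1+1/\tau'}$. This tends to zero, because $2-\kappa<1+1/\tau'$. By Markov's inequality, for at least half of the phases there are at most $n/4$ times that are not isolated. They meet at most $n/4$ of the $n/2$ pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
By Propositions~\ref{prop:elim} and~\ref{prop:growth}, the set $\cG\cap\cG'$ is prevalent. Let $V$ belong to it, and let $\omega$ be of Roth type. Fix $0<\kappa<\min(1,d/2-s)$ and put $b=d/2-s-\kappa$. Given $\lambda\ne0$, choose $m\ge m_1(V,\omega,\kappa)$ so that
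\begin{equation}\label{eq:m}
2^{-bm}\le|\lambda|\le2^m,\qquad B+2\le2^m .
\end{equation}
Let $n$ be as in Lemma~\ref{lem:iso}. If $m_1$ is large, then $n\le2^{dm}$ and
\[
\frac n4\min(1,\lambda^2a_m^2)\ge\frac14m^{-4}2^{(d-\kappa-2b-2s)m}=\frac14m^{-4}2^{\kappa m}\ge m^3 .
\]
So for $|E|\le2^m$, the tuple $(n,x,\omega,\lambda,E)$ is $m$-admissible for a set of $x$ of measure at least $1/2$. Since $\|M_k\|\ge1$ for all $x$, \eqref{eq:growth} and Proposition~\ref{prop:finite} give
\[
nL(\omega,\lambda,E)\ge\tfrac12m^2-Cm\ge1 .
\]
For $|E|>2^m$, formula \eqref{eq:thouless} gives $L\ge\log2$. Therefore
\[
\inf_{E\in\IR}L(\omega,\lambda,E)\ge2^{-dm}>0 .
\]
Theorem~\ref{th:2}(b), which was proved for every $V\in\cG$, now gives localization at all energies for a.e.\ $x$.

If $|\lambda|\le1$, the least $m\ge m_1$ satisfying \eqref{eq:m} obeys $2^{-dm}\ge c|\lambda|^{d/b}$. Since $d/b\to2d/(d-2s)$ as $\kappa\to0$, the last assertion follows.
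\end{proof}

\begin{remark}
For rotations of the circle and $s<1/2$, the bound $\inf_EL>0$ holds for $V\in\cG\cap\cG'$, every $\lambda\ne0$ and every irrational $\omega$. Indeed, let $n$ be a large continued fraction denominator of $\omega$, and choose $m$ with $4n<2^m\le8n$. Then $\|l\omega\|>1/(2n)>2^{1-m}$ for $0<l<n$, so all times are isolated. Since $na_m^2\ge m^{-4}2^{(1-2s)m-3}$, the preceding proof applies.
\end{remark}

\appendix

\section{A rate in the ergodic theorem}

The following standard estimate is a variant of those in Appendix~A of \cite{CGS}. We include the proof because we allow an arbitrary Diophantine exponent for the skew-shift.

\begin{prop}\label{prop:erg}
Let $\omega$ be Diophantine and $0<\alpha\le1$. There are $C$ and $\sigma_0\in(0,1)$ such that, for all $\alpha$-H\"older functions $h$, all $x$ and all $N\ge1$,
\[
\Bigl|\frac1N\sum_{j=0}^{N-1}h(T^jx)-\int_{\TT^d}h\Bigr|\le C[h]_\alpha N^{-\sigma_0}.
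\]
\end{prop}

\begin{proof}
Normalize so that $\int h=0$ and $[h]_\alpha=1$; then $|h|\le1$. The product Fej\'er mean of order $R$ approximates $h$ uniformly within $CR^{-\alpha/2}$, and its Fourier coefficients are bounded by one. So it is enough to estimate
\[
S_\nu=\frac1N\sum_{j=0}^{N-1}z_j,\qquad z_j=\exp(2\pi i\,\nu\cdot T^jx),\qquad0<|\nu|_\infty\le R .
\]
For the shift, and for the skew-shift with $\nu_1=0$, the sum is geometric and $|S_\nu|\le CR^\tau/N$.

In the remaining case, $j\mapsto z_{j+l}\bar z_j$ is a geometric progression with ratio $\exp(2\pi il\nu_1\omega)$. For an integer $1\le Q\le N$, van der Corput's inequality gives
\[
|S_\nu|^2\le\frac2Q+\frac4{QN}\sum_{l=1}^{Q-1}\Bigl|\sum_{j=0}^{N-1-l}z_{j+l}\bar z_j\Bigr|\le\frac2Q+\frac{C(QR)^\tau}N .
\]
Take $Q=R^{2d+2}$ and $R=\lfloor N^c\rfloor$, with $c>0$ so small that $Q(QR)^\tau\le N$. Then $|S_\nu|\le CR^{-d-1}$ in all cases. Summing over $\nu$, we find that the total error is $O(R^{-1}+R^{-\alpha/2})$.
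\end{proof}

\end{document}
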